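\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\Om}{\Omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sym}{sym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Nonuniqueness in the inverse boundary value problem for smooth anisotropic elastic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study whether the stiffness tensor of an anisotropic elastic body is
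determined by its static Dirichlet-to-Neumann map. Unlike the conductivity equation, the
elasticity system has no invariance under changes of variables that would rule this out.
We prove that the answer is nevertheless negative in every dimension $d\ge2$. For each
homogeneous isotropic body we construct an infinite-dimensional family of smooth, fully
symmetric, strongly convex tensors which differ from the given one only inside a prescribed
ball and have exactly the same Dirichlet-to-Neumann map. If the body is a ball, there are also
real-analytic examples. We also use a local interior transmission problem to show that an
interface is determined unless the two materials satisfy a matching condition. Our construction imposes
a condition of this kind on every sphere of a radial medium. This reduces the equations for
all spherical harmonics to a single finite system of ordinary differential equations, in which
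one function remains free.
\end{abstract}

\section{Introduction}\label{sec1}

This paper deals with the problem of finding the stiffness tensor of an anisotropic elastic
body from static measurements of displacement and traction on its boundary. The problem is the
elastic counterpart of Calder\'on's problem, and it arises in the nondestructive testing of
composites, in elastography and in geophysics. The body occupies a bounded domain
$\Om\subset\R^d$, $d\ge2$, and its displacement satisfies $\dive(Ce(u))=0$, where
$e(u)=\sym\nabla u$. The tensor $C$ is positive definite on symmetric matrices and has all the
physical symmetries $C_{ijkl}=C_{jikl}=C_{klij}$. The data are the Dirichlet-to-Neumann (DtN)
map $\Lambda_C$, and the question is whether $\Lambda_C$ determines $C$.

Much is known for isotropic media. Uniqueness was proved in three dimensions for a nearly
constant shear modulus by Nakamura and Uhlmann \cite{NU} and by Eskin and Ralston \cite{ER},
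and in the plane by Imanuvilov and Yamamoto \cite{IY}. For recent progress on the general
isotropic problem in three dimensions, see \cite{DD,DDDZ}. For anisotropic media, the positive
results rely on additional structure. Transversely isotropic tensors are treated by layer
stripping in \cite{NTU} and at the linearized level in \cite{YZ}, and piecewise constant tensors
are treated in \cite{CHN}. The shape of an anisotropic inclusion is recovered in \cite{INT}
under a definiteness condition on the jump. Boundary determination for the elastic wave equation
is studied in \cite{ISSW}. In the negative direction, the closest earlier work known to us is
that of Nakamura and Tanuma \cite{NT}, who found an obstruction to identifying an anisotropic
tensor at the boundary; see also \cite{Ik} for the linearized problem for anisotropic plates.
To our knowledge, it has remained open whether two smooth tensors that agree near the boundary
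and have the same DtN map must coincide.

It is useful to compare with the conductivity equation. An anisotropic conductivity can be
determined only up to a change of variables that fixes the boundary. For $d\ge3$ and smooth
coefficients, the recent preprint \cite{OA1} shows that this is the only ambiguity, while the
counterexample in \cite{OA2} has merely measurable coefficients. Elasticity has no such
invariance (cf.\ \cite{MBW}). Indeed, suppose that $u\mapsto A(x)u(\Phi(x))$ takes the solutions
for one stiffness tensor to solutions for another and preserves boundary values. Infinitesimal
rigid motions solve both systems, so each of them is mapped to itself. The translations give
$A=I$, and the rotations then give $\Phi(x)=x$. One might therefore expect a smooth stiffness
tensor to be determined with no ambiguity at all.

In this paper, we show that this is false in every dimension $d\ge2$, even for a homogeneous
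isotropic body with arbitrary admissible Lam\'e constants. Inside any ball we construct
$C^\infty$, compactly supported, anisotropic perturbations which leave the DtN map exactly
unchanged. They depend on a free function of one variable and can be arbitrarily small in
$C^\infty$. The same construction gives real-analytic tensors on a closed ball with the DtN map
of a constant tensor, and invisible inclusions whose stiffness jumps at every point of the
interface (see Theorem \ref{main} and Corollary \ref{cor}).

In Section \ref{sec3}, we adapt the method of Yang, Zhang and Zhang \cite{YZZ} and of Lu and Zhang
\cite{LZ}, which develops Isakov's use of singular solutions \cite{Is}. If two media give the
same data, then their fields solve an interior transmission problem in a small domain next to an
interface, and this problem can be tested with sources that approach the interface. In
\cite{LZ,YZZ} the local problem is well-posed, which leads to a contradiction. In anisotropic
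elasticity the argument leaves one possibility open: the local problem may be totally degenerate
although the two materials differ. Our construction for $d\ge3$ uses a similar condition, four
equations for five moduli, as a rule for choosing the moduli of a radial medium on
\emph{every} sphere. These equations concern only spherical harmonics of very high degree. The main point
is that they keep the DtN map a rational function of the degree with a single pole, so that all
degrees are controlled by finitely many parameters. The Riccati equation that we use for radial
media is standard (see, e.g., \cite{NS}), and the idea of seeking rational solutions is borrowed
from Bargmann's potentials \cite{Ba}.

The rest of the paper is arranged in the following way. In Section \ref{sec2}, we formulate the
direct problem and reduce it, for radial media, to a Riccati equation. In Section \ref{sec3}, we
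study the local interior transmission problem and obtain the matching condition. In Section
\ref{sec4}, we solve the Riccati equation, treating $d=2$ and $d\ge3$ separately. The
nonuniqueness theorem is stated and proved in Section \ref{sec5}.

\section{The direct problem and its reduction to a Riccati equation}\label{sec2}

In this section, we state the direct problem and give a criterion for computing the DtN map of a
radial medium. All functions are real. A \emph{stiffness tensor} on a bounded Lipschitz domain
$\Om$ is a bounded measurable field $C$ of symmetric linear maps on the space of symmetric
$d\times d$ matrices which is uniformly positive definite (strongly convex).

\medskip
{\bf Boundary Value Problem (BVP):} Given $f\in H^{1/2}(\pa\Om)^d$, find $u\in H^1(\Om)^d$ with
$\dive(Ce(u))=0$ in $\Om$ and $u=f$ on $\pa\Om$.
\medskip

This problem is well-posed by Korn's inequality. The DtN map $\Lambda_C$ sends $f$ to the
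traction of $u$. It is symmetric, so it is determined by the quadratic form
\begin{equation}\label{min}
\langle\Lambda_Cf,f\rangle=\min\Big\{\int_\Om Ce(v):e(v)\dd x\ :\ v\in H^1(\Om)^d,\
v|_{\pa\Om}=f\Big\}.
\end{equation}
After multiplication by a positive constant, every constant isotropic stiffness tensor has shear
modulus $1$ and takes the form
\[
C^\xi e=(\xi-1)(\tr e)I+2e,\qquad \xi>1-2/d.
\]
We fix $\xi_0>1-2/d$ and call $C_0:=C^{\xi_0}$ the background tensor.

Let $B$ be the unit ball, and put $m=d-1$, $r=|x|$, $\hat x=x/r$ and
$\Pi=I-\hat x\otimes\hat x$. For a symmetric matrix $e$, write
\[
e_{rr}=\hat x\cdot e\hat x,\qquad e_{rT}=\Pi e\hat x,\qquad \theta=\tr(\Pi e\Pi),\qquad
e_T^0=\Pi e\Pi-\theta\,\Pi/m.
\]
We call $C$ \emph{radial} if
\begin{equation}\label{rad}
Ce:e=\alpha^{-1}(e_{rr}+\beta\theta)^2+\gamma\theta^2+2N|e_T^0|^2+4L|e_{rT}|^2,
\end{equation}
where the moduli $\alpha,\beta,\gamma,N,L$ are continuous functions of $r\in[0,1]$ and
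$\alpha,\gamma,N,L>0$. Such a $C$ is a stiffness tensor on $B$. We set
\[
\eta=1/L,\qquad \nu=2(m-1)N/m.
\]
The tensor $C^\xi$ is radial, with $\alpha=1/(1+\xi)$, $\beta=1-2\alpha$, $\gamma=2\beta+2/m$ and
$N=L=1$.

Let $Y$ run through an orthonormal basis of spherical harmonics on $S^{d-1}$, of degrees
$\ell\ge0$. Let $X$ run through an orthonormal basis of divergence-free tangential vector
spherical harmonics, of degrees $\ell\ge1$. For $d=2$ the only such $X$ is the rotation field,
with $\ell=1$. Throughout the paper,
\[
j=\ell-1,\qquad \kappa=\ell(\ell+d-2)=(j+1)(j+m),\qquad\text{so that}\quad \kappa-m=j(j+d).
\]
The fields $Y\hat x$, $\nabla_SY$ and $X$ form a complete orthogonal system in $L^2(S^{d-1})^d$.
The eigenvalues of the Hodge Laplacian on $Y$ and $X$ are $\kappa$ and $(\ell+1)(\ell+d-3)$,
respectively \cite{IT}. Bochner's formula therefore gives
\[
\|\nabla_SY\|^2=\kappa,\qquad \|\nabla_S^2Y\|^2=\kappa(\kappa-m+1),\qquad
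2\|\sym\nabla_SX\|^2=\kappa-m,
\]
and shows that the tensors $\nabla_S^2Y$ and $\sym\nabla_SX$ belonging to different basis
elements are orthogonal.

We call $U(r)Y\hat x+V(r)\nabla_SY$ a \emph{spheroidal} mode, with $V$ absent if $\ell=0$, and
$W(r)X$ a \emph{toroidal} mode. Put $t=\log r$ and denote $\pa_t$ by a dot. For a spheroidal mode,
\[
re_{rr}=\dot UY,\qquad 2re_{rT}=(\dot V-V+U)\nabla_SY,\qquad r\,\Pi e\Pi=V\nabla_S^2Y+UY\Pi.
\]
For a toroidal mode, $e_{rr}=0$, $2re_{rT}=(\dot W-W)X$ and $r\,\Pi e\Pi=W\sym\nabla_SX$.
Hence the energy of a field in a radial medium is the sum of the energies of its modes. These are
$\int_{-\infty}^0Er^{d-2}\dd t$ and $\int_{-\infty}^0E_Tr^{d-2}\dd t$, respectively, where
\begin{align*}
E&=\alpha^{-1}(\dot U+\beta\vartheta)^2+\gamma\vartheta^2+\nu\kappa(\kappa-m)V^2
   +L\kappa(\dot V-V+U)^2,\qquad \vartheta:=mU-\kappa V,\\
E_T&=L(\dot W-W)^2+Nj(j+d)W^2.
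\end{align*}

Now consider a function $T(t)$ and a quadratic form with $t$-dependent coefficients,
\[
Q=Z_1U^2+2\kappa ZUV+\kappa Z_2V^2,\qquad P:=Z_1U+\kappa ZV,\qquad R:=ZU+Z_2V.
\]
Let $\cD=\pa_t+d-2$. On a form, $\cD$ acts on the coefficients only. Completing squares gives
\begin{align}
E-r^{2-d}\frac{\mathrm d}{\mathrm dt}\big(r^{d-2}Q\big)
 &=\alpha^{-1}(\dot U+\beta\vartheta-\alpha P)^2+L\kappa(\dot V-V+U-\eta R)^2\nonumber\\
 &\quad+\cR(Q)-\cD Q,\label{sq1}\\
E_T-r^{2-d}\frac{\mathrm d}{\mathrm dt}\big(r^{d-2}jTW^2\big)
 &=L(\dot W-W-\eta jTW)^2\nonumber\\
 &\quad+j\big[(N-\eta T^2)j+dN-2T-\cD T\big]W^2,\label{sq2}
\end{align}
where
\begin{equation}\label{calR}
\cR(Q)=\gamma\vartheta^2+2\beta\vartheta P-\alpha P^2+\nu\kappa(\kappa-m)V^2-\eta\kappa R^2
+2\kappa R(U-V).
\end{equation}
The \emph{Riccati equation} $\cD Q=\cR(Q)$ has the components
\begin{align}
\cD Z_1&=\gamma m^2+2\beta mZ_1-\alpha Z_1^2+\kappa Z(2-\eta Z),\label{r1}\\
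\cD Z&=-\gamma m+\beta(mZ-Z_1)-\alpha Z_1Z-\eta ZZ_2+Z_2-Z,\label{r2}\\
\cD Z_2&=\kappa(\gamma-2\beta Z-\alpha Z^2)+\nu(\kappa-m)-\eta Z_2^2-2Z_2.\label{r3}
\end{align}
For $\ell=0$ only \eqref{r1} is relevant. The last term in \eqref{sq2} vanishes if
\begin{equation}\label{tor}
N=\eta T^2,\qquad \cD T=dN-2T.
\end{equation}
For $d=2$ it vanishes in any case, because then $j=0$ for the only toroidal mode. The squares in
\eqref{sq1} and \eqref{sq2} vanish when
\begin{equation}\label{first}
\dot U=\alpha P-\beta\vartheta,\qquad \dot V=V-U+\eta R,\qquad \dot W=(1+\eta jT)W.
\end{equation}
The next lemma describes the isotropic case.

\begin{lemma}\label{iso}
For $C=C^\xi$, the equations \eqref{tor} and $\cD Q=\cR(Q)$ are solved by $T=1$ and by the
$t$-independent forms
\begin{equation}\label{Qiso}
Q^\xi_\ell=2j(U^2+\kappa V^2)-Z^\xi(j+m)(U-\ell V)^2,\qquad
Z^\xi=\frac{2\ell+d-4-\xi d}{(2+\xi)\ell+d-2}\qquad(\ell\ge1),
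\end{equation}
and $Q^\xi_0=(d(\xi-1)+2)U^2$. For $\ell\ge1$ the system \eqref{first} for $(U,V)$ has the
eigenvalues $\ell-1$ and $\ell+1$, and for $\ell=0$ it reads $\dot U=U$.
\end{lemma}

\begin{proof}
Let $\ell\ge1$ and $p=r^\ell Y$. The classical fields
\[
u_1=\nabla p,\qquad u_2=A_1r^2\nabla p+A_2\,xp,\qquad A_1=2+\xi(\ell+d),\quad
A_2=-2\big((2+\xi)\ell+d-2\big),
\]
solve $\Delta u+\xi\nabla\dive u=0$. Their components are $(U,V)=r^{\ell-1}(\ell,1)$ and
$(U,V)=r^{\ell+1}(\ell A_1+A_2,A_1)$, which are independent since $A_2\ne0$. By scaling, the energy
of a linear combination in $\{|x|<r\}$ is $r^{d-2}Q(U(r),V(r))$ for a fixed form $Q$. Integration by
parts gives $P=(\dot U+\beta\vartheta)/\alpha$ and $R=\dot V-V+U$. Thus \eqref{first} holds, and
\eqref{sq1} yields $\cD Q=\cR(Q)$.

For $u_1$ we find $P=2jU$ and $R=2jV$. Hence $Q-2j(U^2+\kappa V^2)$ is a multiple of $(U-\ell V)^2$.
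So $Q$ has the form \eqref{Qiso} for some number $Z^\xi$, and $R=2jV+Z^\xi(U-\ell V)$. For $u_2$ at
$r=1$ we have $R=2\ell A_1+A_2$. Therefore $Z^\xi=1+2A_1/A_2$, as claimed. For $\ell=0$ we argue in
the same way with $u=x$. The statement on $T$ is clear.
\end{proof}

\begin{lemma}\label{verify}
Let $C$ be radial. Suppose that $Q_\ell(t)$, $\ell\ge0$, solve the Riccati equation on
$(-\infty,0]$, that $Q_1$ is a multiple of $(U-V)^2$, and, if $d\ge3$, that $T>0$ solves
\eqref{tor}. Suppose also that, for some $\xi$, the moduli and each $Q_\ell$ differ from those of
$C^\xi$ by $O(r^2)$ as $r\to0$. If $Q_\ell(0)=Q_\ell^{\xi_0}$ for all $\ell$, and $T(0)=1$ when
$d\ge3$, then $\Lambda_C=\Lambda_{C_0}$ on $\pa B$.
\end{lemma}

\begin{proof}
Let $v$ be smooth on $\ov B$. Then $v=v(0)+O(r)$, and constant vectors are spheroidal with $\ell=1$
and $U=V$. So, for each mode of $v$, the terms $r^{d-2}Q_\ell$ and $r^{d-2}jTW^2$ tend to zero as
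$r\to0$. Integrating \eqref{sq1} and \eqref{sq2}, we see that the energy of the mode is at least
the value of $Q_\ell$, respectively $jTW^2$, at $r=1$. By density this holds for all
$v\in H^1(B)^d$.

Conversely, prescribe the boundary value of one mode and solve \eqref{first} inwards. The system
for $(U,V)$ is an $O(\mathrm e^{2t})$ perturbation of the constant system in Lemma \ref{iso}. For
$\ell\ne1$, Gronwall's inequality shows that $U,V,\dot U,\dot V=O(r)$. For $\ell=1$, the quantities
$\vartheta,P,R$, and hence $\dot U$ and $\dot V$, are bounded multiples of $U-V$, and
$\dot U-\dot V=(2+O(r^2))(U-V)$. So the mode is a constant vector plus a mode whose components and
their $t$-derivatives are $O(r^2)$. In the toroidal case $W,\dot W=O(r)$. In each case we obtain a
Lipschitz field on $\ov B$ which attains the lower bound.

By \eqref{min}, if $f$ is a finite sum of modes, then $\langle\Lambda_Cf,f\rangle$ is the sum of the
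corresponding values of $Q_\ell^{\xi_0}$ and $jW^2$. By Lemma \ref{iso} the same is true for $C_0$.
Such $f$ are dense, so $\Lambda_C=\Lambda_{C_0}$.
\end{proof}

\section{The local interior transmission problem}\label{sec3}

In this section, we adapt the argument of \cite{LZ,YZZ} to find out what an invisible inclusion
must look like at its interface. Let $H$ be an open half-space and let $C$ be a constant stiffness
tensor. We write $\dot H^1_0(H)$ and $\dot H^1(\R^d)$ for the completions of $C_c^\infty(H)^d$ and
$C_c^\infty(\R^d)^d$ in the norm $\|\nabla v\|_{L^2}$. The second space consists of all fields with
gradient in $L^2$, modulo constants, and those fields which vanish outside $H$ form the first.
Shrinking the small domain of \cite{LZ,YZZ} to a point leads to the following problem.

\medskip
{\bf Interior Transmission Problem (ITP):} Find $w_1,w_2$ with gradients in $L^2(H)$ such that
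$\dive(Ce(w_1))=\dive(C_0e(w_2))=0$ in $H$, and $w_1,w_2$ have the same displacement and the same
traction on $\pa H$.
\medskip

We say that $C$ \emph{matches} $C_0$ on $H$ if (ITP) has a solution for every prescribed
displacement $f|_{\pa H}$ with $f\in C_c^\infty(\R^d)^d$. Equivalently, the surface impedance
\[
\mathcal I_C(f)=\min_{v\in\dot H^1_0(H)}\int_HCe(f+v):e(f+v)\dd x
\]
satisfies $\mathcal I_C=\mathcal I_{C_0}$.

An \emph{inclusion} is a pair $(D,C)$ with the following properties. The set $D\Subset\Om$ is open,
possibly empty, with $C^1$ boundary and with $\R^d\setminus\ov D$ connected. The stiffness tensor
$C$ equals $C_0$ outside $\ov D$ and is continuous on $\ov D$. A point $x\in\pa D$ is
\emph{matched} if $C(x)$ matches $C_0$ on the inner tangent half-space at $x$.

\begin{theorem}\label{itp}
Let $(D_1,C_1)$ and $(D_2,C_2)$ be inclusions with $\Lambda_{C_1}=\Lambda_{C_2}$, and let $G$ be the
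unbounded component of $\R^d\setminus(\ov D_1\cup\ov D_2)$. Then every point of
$\pa G\setminus\ov D_2$ is a matched point of $\pa D_1$. In particular, if the unmatched points are
dense in $\pa D_1$ and in $\pa D_2$, then $D_1=D_2$.
\end{theorem}

\begin{proof}
{\bf Step 1.} We show that sources in $G$ produce the same field in $G$.

Let $v_1,v_2$ solve (BVP) for $C_1,C_2$ with the same data $f$. Their difference, extended by zero
outside $\Om$, solves the system for $C_0$ in $G$. It is analytic there, and so it vanishes in $G$.
For a matrix field $F\in C_c^\infty(G\cap\Om)^{d\times d}$, define $u_i\in H_0^1(\Om)^d$ by
\begin{equation}\label{src}
\int C_ie(u_i):e(v)\dd x=\int F:\nabla v\dd x\qquad\text{for all }v\in H_0^1(\Om)^d.
\end{equation}
The traction of $u_i$, applied to $f$, is $\int C_ie(u_i):e(v_i)-\int F:\nabla v_i=-\int F:\nabla v_i$.
This does not depend on $i$. So $u_1-u_2$ has zero Cauchy data on $\pa\Om$, and as before
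$u_1=u_2$ in $G\cap\Om$.

{\bf Step 2.} We let the sources approach the interface.

Take a point of $\pa G\setminus\ov D_2\subset\pa D_1$ as the origin. Let $H$ and $H^+$ be the inner
and outer tangent half-spaces. Near the origin the exterior side of $\pa D_1$ lies in $G$. For
$F\in C_c^\infty(H^+)^{d\times d}$ and small $\vep$, we may therefore apply Step 1 to $F(x/\vep)$. By
Korn's inequality the fields $\vep^{-1}u_i(\vep x)$, extended by zero, are bounded in
$\dot H^1(\R^d)$. The tensors $C_i(\vep x)$ converge boundedly almost everywhere to $C_i^\infty$,
where $C_2^\infty=C_0$, and $C_1^\infty$ equals $C_1(0)$ in $H$ and $C_0$ in $H^+$. So the rescaled
fields converge weakly to the unique solutions $w_i\in\dot H^1(\R^d)$ of
\begin{equation}\label{lim}
\int C_i^\infty e(w_i):e(v)\dd x=\int_{H^+}F:\nabla v\dd x\qquad\text{for all }v\in\dot H^1(\R^d),
\end{equation}
and $\nabla w_1=\nabla w_2$ in $H^+$. By density this remains true for all
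$F\in L^2(H^+)^{d\times d}$. Thus, after adjusting a constant, $(w_1,w_2)$ solves (ITP).

{\bf Step 3.} We show that every displacement occurs.

Given $f\in C_c^\infty(\R^d)^d$, let $w$ equal $f$ in $H^+$ and the minimizing field for
$\mathcal I_{C_0}(f)$ in $H$. For $v\in\dot H^1(\R^d)$, let $v^\sharp$ be the even extension of
$v|_{H^+}$. Since $v-v^\sharp\in\dot H_0^1(H)$, we have $\int C_0e(w):e(v)=\int C_0e(w):e(v^\sharp)$,
and this is bounded by a multiple of $\|\nabla v\|_{L^2(H^+)}$. By the Riesz theorem, $w=w_2$ for
some $F\in L^2(H^+)^{d\times d}$. The corresponding $w_1$ may be taken equal to $f$ in $H^+$, so it is
the minimizing field for $\mathcal I_{C_1(0)}(f)$ in $H$. Taking $v=w_i$ in \eqref{lim} shows that
$w_1$ and $w_2$ have the same total energy $\int_{H^+}F:\nabla f$. Subtracting the common energy in
$H^+$ gives $\mathcal I_{C_1(0)}(f)=\mathcal I_{C_0}(f)$.

Finally, $\pa G\setminus\ov D_2$ is relatively open in $\pa D_1$, and the same holds with the indices
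exchanged. If the unmatched points are dense, both sets are empty, so $\pa G\subset\ov D_1\cap\ov D_2$.
Then $G$ is open and closed in each connected set $\R^d\setminus\ov D_i$, and $D_1=D_2$.
\end{proof}

Taking $D_2=\varnothing$, we see that an invisible inclusion is matched at every point of its
boundary. For a radial medium, the half-space limit corresponds to $j\to\infty$. If we insert
$Z_1=z_1j+O(1)$, $Z=z+O(1/j)$ and $Z_2=z_2j+O(1)$ in \eqref{r1}--\eqref{r3}, then the terms of
highest order on the right-hand sides cancel exactly when
\begin{equation}\label{match}
\alpha z_1^2=z(2-\eta z),\qquad z_1(\beta+\alpha z)=z_2(1-\eta z),\qquad
\gamma+\nu=2\beta z+\alpha z^2+\eta z_2^2.
\end{equation}
We call these the \emph{matching equations}.

\begin{remark}
The numbers $z_1,z,z_2,T$ play the role of the entries of the surface impedance. Once they are
given, \eqref{match} and $N=\eta T^2$ are four equations for the five moduli, and $\eta$ is free.
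This suggests choosing the material on each sphere so that it matches the ball inside that sphere.
In the next section we simply use \eqref{match} as the definition of $\alpha,\beta,\gamma$.
\end{remark}

\section{Solvability of the Riccati equation}\label{sec4}

In this section, we construct radial media that satisfy the hypotheses of Lemma \ref{verify}. We
write $s=r^2$, and the free function is taken from
\[
\mathcal X_\delta=\{\psi\in C^\infty([0,1])\ :\ \psi(1)=\psi'(1)=0,\ \|\psi\|_{C^2}<\delta\}.
\]

\subsection{Case 1: $d=2$}

Here $e_T^0=0$ and $\nu=0$, so $N$ plays no role, and the forms $Q_\ell$ can be kept constant. Write
$K=\xi_0>0$ and consider
\begin{equation}\label{plane}
Ce:e=K(\tr e)^2+M(e_{rr}-\theta)^2+4L|e_{rT}|^2,
\end{equation}
which is $C_0$ when $M=L=1$.

\begin{lemma}\label{d2}
Suppose that the positive functions $M(r)$ and $L(r)$ satisfy
\begin{equation}\label{LC}
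\frac{(K+1)^2}{K+M}+\frac1L=K+2.
\end{equation}
Then the forms $Q_\ell^{\xi_0}$, $\ell\ge0$, solve the Riccati equation of the medium \eqref{plane}.
\end{lemma}

\begin{proof}
We have $\alpha=1/(K+M)$, $\beta=2K\alpha-1$ and $\gamma=4K-4K^2\alpha$. Since $\kappa=\ell^2$,
\[
\cR(Q)=4K\vartheta^2-2\vartheta P+2\ell^2R(U-V)-\alpha(P-2K\vartheta)^2-\eta\ell^2R^2.
\]
We claim that $P-2K\vartheta=(K+1)\ell R$ for $Q=Q_\ell^{\xi_0}$. For $\ell=0$ both sides vanish. For
$\ell\ge1$ it suffices to check two vectors. At $(U,V)=(\ell,1)$ we have $P=2\ell j$,
$\vartheta=-\ell j$ and $R=2j$. At $(U,V)=(1,0)$ we have $P=2j-\ell Z^{\xi_0}$, $\vartheta=1$ and
$R=Z^{\xi_0}$, where $(K+2)\ell Z^{\xi_0}=2j-2K$. The claim holds in both cases.

Hence $\cR(Q_\ell^{\xi_0})$ depends on $M$ and $L$ only through $(K+1)^2\alpha+\eta$. By \eqref{LC},
this has the same value as for $C_0$, and Lemma \ref{iso} applies.
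\end{proof}

Equation \eqref{LC} determines $M>0$ as an analytic function of $L>1/(K+2)$. For
$\psi\in\mathcal X_\delta$ with $\delta\le1/2$, we define $C_\psi$ by \eqref{plane} and \eqref{LC} with
\begin{equation}\label{L2}
L=1+s^2\psi''(s).
\end{equation}

\begin{remark}
Equation \eqref{LC} can be written as $(K^{-1}+L^{-1})(K^{-1}+M^{-1})=(K^{-1}+1)^2$. This is the
relation of Lurie and Cherkaev \cite{LC} for the effective shear modulus of a planar polycrystal
with square symmetry. Lemma \ref{d2} needs no smallness, so the planar examples can be strongly
anisotropic.
\end{remark}

\subsection{Case 2: $d\ge3$}

In this case we let the forms vary with $t$ inside a family with six parameters. We regard $j$ as an
indeterminate. For a \emph{state} $S=(a,b,c,h,g,y)\in\R^6$, put
\begin{equation}\label{ansatz}
Q_S=ajU^2+b(mU^2-2\kappa UV+\kappa V^2)+cj\kappa V^2+\frac{hq^2}{j+y},\qquad q=(m+gj)U-\kappa V.
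\end{equation}
With the abbreviations
\[
z_1=a+hg^2,\quad z=-b-hg,\quad z_2=c+h,\quad \omega=m-gy,\quad
\kappa_y=\kappa|_{j=-y}=(y-1)(y-m),
\]
the coefficients of $Q_S$ are
\begin{equation}\label{pf}
\begin{gathered}
Z_1=z_1j+hg\omega-mz+\frac{h\omega^2}{j+y},\qquad Z=z-\frac{h\omega}{j+y},\\
Z_2=cj+b+\frac{h\kappa}{j+y}=z_2j+b+h(d-y)+\frac{h\kappa_y}{j+y}.
\end{gathered}
\end{equation}
We call $S$ \emph{admissible} if $1<y<m$ and $h,\omega,z_1,z_2>0$. Then $Q_S$ is defined for every
degree $\ell\ge0$. Given an admissible $S$ and numbers $\eta,\nu$, we always define
$\alpha,\beta,\gamma$ by the matching equations \eqref{match}. The following lemma is the key step.

\begin{lemma}\label{closure}
For admissible $S$ there is a unique vector $\mathcal F(S,\eta,\nu)\in\R^6$, analytic in its
arguments, such that $\cR(Q_S)=\mathcal F\cdot\nabla_SQ_S$ identically in $j,U,V$, where the gradient
is taken in the six parameters. Consequently $Q_{S(t)}$ solves the Riccati equation for all degrees
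at once if and only if
\begin{equation}\label{ode}
(\cD a,\cD b,\cD c,\cD h,\dot g,\dot y)=\mathcal F(S,\eta,\nu).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the linear space of forms $\zeta_1U^2+2\kappa\zeta UV+\kappa\zeta_2V^2$ such that
\begin{itemize}
\item[(a)] $\zeta_1,\zeta,\zeta_2$ are rational in $j$, with no finite pole other than $j=-y$;
\item[(b)] $\zeta_1,\zeta_2=O(j)$ and $\zeta=O(1)$ as $j\to\infty$;
\item[(c)] at $j=0$ the form is a multiple of $(U-V)^2$.
\end{itemize}
The form $Q_S$ and its six partial derivatives belong to $\mathcal V$. So does $\cR(Q_S)$. Indeed,
(a) follows from the right-hand sides of \eqref{r1}--\eqref{r3}, and (b) is \eqref{match}. Property
(c) follows from \eqref{calR}, because at $j=0$ we have $\kappa=m$, and $\vartheta,P,R$ are multiples
of $U-V$.

Let $q_y=\omega U-\kappa_yV$ be the value of $q$ at $j=-y$. By \eqref{pf}, $P$ and $R$ have simple
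poles at $j=-y$ with residues $h\omega q_y$ and $-hq_y$. By \eqref{calR}, the polar part of $\cR(Q_S)$
therefore lies in the three-dimensional space spanned by
\[
\frac{q_y^2}{(j+y)^2},\qquad \frac{q_yU}{j+y},\qquad \frac{q_yV}{j+y}.
\]
The polar parts of
\[
\pa_yQ_S=-\frac{hq^2}{(j+y)^2},\qquad \pa_hQ_S=\frac{q^2}{j+y},\qquad \pa_gQ_S=\frac{2hjUq}{j+y}
\]
form a basis of this space, since $hy\ne0$ and since $U$ and $q_y$ are independent. So there is a
unique combination of these three forms whose subtraction from $\cR(Q_S)$ removes the pole.

As $\kappa_y\ne0$, the remainder is an element of $\mathcal V$ with polynomial coefficients
$\zeta_1,\zeta,\zeta_2$. By (b), $\zeta$ is constant and $\zeta_1,\zeta_2$ are affine in $j$. By (c),
$\zeta_1(0)=-m\zeta$ and $\zeta_2(0)=-\zeta$. Hence the remainder is a unique combination of
$\pa_aQ_S$, $\pa_bQ_S$ and $\pa_cQ_S$. All six coefficients are obtained from nonsingular linear
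systems with analytic entries. The last assertion holds because $Q_S$ is linear in $(a,b,c,h)$.
\end{proof}

The isotropic media belong to this family. For $\xi>1-2/d$, let $S_\xi$ be the state
\begin{equation}\label{Sxi}
a=c=\frac{d-4}{d-2},\quad b=-\frac d{d-2},\quad h=\frac d{d-2}-\frac2{2+\xi},\quad g=1,\quad
y=1+\frac{d-2}{2+\xi}.
\end{equation}
It is admissible, and
\begin{equation}\label{isoval}
z=\frac2{2+\xi},\qquad z_1=z_2=2-z,\qquad y-1=\frac{(d-2)z}2,\qquad \omega=\frac{(d-2)z_2}2.
\end{equation}
Since $g=1$ and $a=c=b+2$, formula \eqref{ansatz} reduces to \eqref{Qiso} with
$-b-h(j+m)/(j+y)$ in place of $Z^\xi$. These two functions of $j$ have the same pole, the same value
$z$ at infinity and the same value $d/(d-2)$ at $j=-m$, so they coincide. Thus
$Q_{S_\xi}=Q_\ell^\xi$ for $\ell\ge1$, and substitution gives the same for $\ell=0$. By Lemma
\ref{iso}, this form satisfies the Riccati equation of $C^\xi$ for infinitely many $j$, hence
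identically in $j$. Therefore, when $S=S_\xi$ and $N=L=1$, the equations \eqref{match} return the
moduli of $C^\xi$, and $S_\xi$ is a stationary solution of \eqref{ode}.

We now choose $N$ and $L$. Given $\psi\in\mathcal X_\delta$, put
\begin{equation}\label{control}
\varphi=1+s^2\psi(s),\qquad T=\varphi+\frac{\dot\varphi}{d-2},\qquad N=T+\frac{\dot T}d,\qquad
L=\frac{T^2}N.
\end{equation}
For small $\delta$ these functions are positive. They satisfy \eqref{tor}, and $\varphi=T=1$ at
$r=1$. Let $S(t)$ be the maximal admissible solution of \eqref{ode} for $t\le0$ with
$S(0)=S_{\xi_0}$. To continue it to the centre of the ball, we need four identities.

\begin{lemma}\label{integrals}
Along $S(t)$ we have
\begin{gather}
c=\frac{d-4}{d-2}\,T,\qquad b=-\frac d{d-2}\,T,\qquad a=c+4(\varphi-T),\label{abc}\\
J:=\frac T{z_2}\Big(\frac{h\omega^2}{z_1}-\kappa_y\Big)=\frac{d(d-2)}4.\label{J}
\end{gather}
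\end{lemma}

\begin{proof}
Equations \eqref{r1}--\eqref{r3} hold identically in $j$. At $j=-1$ and $j=-m$ we have $\kappa=0$,
and $Z_2$ equals $b-c$ and $b-mc$, respectively. By \eqref{r3}, both functions solve
\[
\cD\chi=-2(d-2)\eta T^2-\eta\chi^2-2\chi.
\]
By \eqref{tor}, so do $-2T$ and $-(d-2)T$, and these have the same respective values at $t=0$. Hence
$b-c=-2T$ and $b-mc=-(d-2)T$, which gives $b$ and $c$.

Next take $U=V=1$ and let $j\to0$. Then $Q_S=\tau j+O(j^2)$ with $\tau=a+mc-db$. Since
$\vartheta,P,R=O(j)$, we also have $\cR(Q_S)=\nu md\,j+O(j^2)$. So
$\cD\tau=2(d-2)dN=2(d-2)(\cD T+2T)$. The functions $\frac14(\tau-2(d-2)T)$ and $\varphi$ therefore
both solve $\cD\chi=(d-2)T$ with $\chi(0)=1$. They are equal, which gives $a$.

To prove \eqref{J}, insert \eqref{pf} in \eqref{r1} and write $a_0=hg\omega-mz$. The coefficients of
$j$, $(j+y)^{-2}$ and $(j+y)^{-1}$ give
\begin{align}
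\cD z_1&=2z_1(\beta m-\alpha a_0)+d\alpha z_1^2-2h\omega(1-\eta z),\label{z1}\\
\dot y&=h(\alpha\omega^2+\eta\kappa_y),\nonumber\\
\cD(h\omega^2)&=2h\omega^2(\beta m-\alpha a_0+\alpha z_1y)+(2y-d)\eta h^2\omega^2
-2h\omega\kappa_y(1-\eta z).\nonumber
\end{align}
For $\Theta=h\omega^2/z_1$ it follows that
\[
\dot\Theta=(2y-d)(\alpha z_1+\eta h)\Theta+\frac{2h\omega(1-\eta z)}{z_1}(\Theta-\kappa_y),\qquad
\dot\kappa_y=(2y-d)(\alpha z_1\Theta+\eta h\kappa_y).
\]
Subtracting, we get
\[
\pa_t(\Theta-\kappa_y)=\Gamma(\Theta-\kappa_y),\qquad
\Gamma:=h\Big[(2y-d)\eta+\frac{2\omega(1-\eta z)}{z_1}\Big].
\]
On the other hand, the coefficient of $j$ in \eqref{r3}, together with \eqref{match}, gives
\[
\cD z_2=d\eta z_2^2+2h\omega(\beta+\alpha z)-2\eta z_2\big(b+h(d-y)\big)-2z_2
=z_2\big[\Gamma+\eta(dc-2b)-2\big].
\]
By \eqref{abc} we have $dc-2b=d\cdot T$, so by \eqref{tor} the last bracket equals
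$\Gamma+(\cD T)/T$. Thus
\begin{equation}\label{z2}
\pa_t(z_2/T)=\Gamma z_2/T,
\end{equation}
and $J$ is constant. By \eqref{Sxi} and \eqref{isoval}, at any state $S_\xi$ we have
$\Theta-\kappa_y=\frac12(d-2)\omega(h+z)=\frac12d\,\omega$. With $T=1$ this gives $J=d(d-2)/4$.
\end{proof}

We use \eqref{abc} to eliminate $a,b,c$. At $S_{\xi_0}$, with $\varphi=T=1$,
\[
\pa_hJ=\frac1{z_2}\Big(\frac{c\,\omega^2}{z_2^2}-J\Big)=-\frac{d-2}{z_2}\ne0.
\]
So near this point \eqref{J} determines $h$ as an analytic function of $(g,y,\varphi,T)$. Put
$\sigma=g-1$ and let $y_0$ be the value of $y$ in $S_{\xi_0}$. The state, the moduli and the
right-hand side of \eqref{ode} are now analytic functions of
\[
(\sigma,y,\varphi,T,N)\quad\text{in a neighbourhood $\mathcal O$ of }(0,y_0,1,1,1).
\]
We take $\mathcal O$ so small that the state is admissible and $\alpha,\gamma,N,L,T>0$ on its closure.
Since every $S_\xi$ satisfies \eqref{J}, the points $(0,y,1,1,1)$ of $\mathcal O$ correspond to the
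isotropic states $S_\xi$ with $\xi$ near $\xi_0$. The last two equations of \eqref{ode} become
\begin{equation}\label{red}
\dot\sigma=F_1(\sigma,y,\varphi,T,N),\qquad \dot y=F_2(\sigma,y,\varphi,T,N).
\end{equation}
We shall also need the combination
\begin{equation}\label{k2}
k_2:=(1-\beta)^2/\alpha+\gamma+\nu-4L.
\end{equation}

\begin{lemma}\label{taylor}
For $\varphi=T=N=1$ we have $F_1=2\sigma+O(\sigma^2)$, $F_2=O(\sigma)$ and $k_2=O(\sigma^2)$, for all
$y$ near $y_0$.
\end{lemma}

\begin{proof}
The statement on $F_2$ holds because the states $S_\xi$ are stationary. For the other two, note that
now $\eta=1$, $a=c=b+2=(d-4)/(d-2)$ and $2-z=c+hg$. The proof of Lemma \ref{integrals} shows that,
for these constant values of $\varphi,T,N$, a solution of \eqref{ode} starting at such a state keeps
$a,b,c$ constant and satisfies \eqref{z1} and \eqref{z2}. Hence $\dot h=\Gamma z_2$ and
$2hg\dot g=\dot z_1-g^2\dot h$. With $\rho=\omega/z_1$, equations \eqref{z1} and \eqref{match} give
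\begin{align*}
2hg\dot g={}&2(1-z)(mc+hgy)+z(2-z)(d-2hg\rho)-(d-2)(c+hg^2)\\
&-hg^2z_2\big[2y-d+2(1-z)\rho\big].
\end{align*}
We have $gz_2=2-z+c\sigma$ and
\[
z(2-z)+gz_2(1-z)=z_1-\sigma(1-c)(2-z).
\]
So the terms containing $\rho$ add up to $2hg[gy-m+\sigma(1-c)(2-z)\rho]$. After this substitution,
the terms containing $y$ explicitly add up to $2hg\sigma(1-c)y$. The terms containing neither $\rho$
nor $y$ are
\[
2mc(1-z)+dz(2-z)-(d-2)(c+hg^2)+dhg^2z_2-2mhg=hg\sigma\big[2-d(1-c)\big],
\]
where we used $2-z=c+hg$ and $(d-2)c=d-4$. Since $1-c=2/(d-2)$, we obtain
\[
\dot g=\sigma\Big[1+\frac2{d-2}\Big((2-z)\rho+y-\frac d2\Big)\Big].
\]
At $\sigma=0$ we have $(2-z)\rho=\omega=m-y$, so the bracket equals $2$. This proves the statement
on $F_1$.

Finally, \eqref{match} with $\eta=1$ gives
\[
k_2+4=z_2^2+2z+\frac{\big(z_1-z_2(1-z)\big)^2}{z(2-z)}.
\]
Inserting $z_1=2-z+hg\sigma$ and $z_2=2-z-h\sigma$, we find
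\[
k_2=\sigma^2\Big[2h+h^2+\frac{h^2(g+1-z)^2}{z(2-z)}\Big].\qedhere
\]
\end{proof}

\begin{theorem}\label{global}
If $\delta$ is small enough, then for every $\psi\in\mathcal X_\delta$ the solution $S(t)$ exists for
all $t\le0$, and $(\sigma,y,\varphi,T,N)$ stays in a compact subset of $\mathcal O$. Moreover,
$w:=\sigma/s$ and $y$ are $C^\infty$ functions of $s\in[0,1]$, and they are analytic if $\psi$ is.
\end{theorem}

\begin{proof}
Since $\pa_t=2s\pa_s$, \eqref{control} gives $(\varphi,T,N)=(1,1,1)+s^2\Psi(s)$. The components of
$\Psi$ are linear combinations of $\psi$, $s\psi'$ and $s^2\psi''$. By Lemma \ref{taylor} and
Taylor's formula,
\[
F_1=2\sigma+\sigma^2f_1+s^2\Psi\cdot G_1,\qquad F_2=\sigma f_2+s^2\Psi\cdot G_2,
\]
where $f_i$ and $G_i$ are analytic functions of $(\sigma,y,\varphi,T,N)$. The substitution
$\sigma=sw$ turns \eqref{red} into
\begin{equation}\label{reg}
2\frac{\mathrm dw}{\mathrm ds}=w^2f_1+\Psi\cdot G_1,\qquad
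2\frac{\mathrm dy}{\mathrm ds}=wf_2+s\Psi\cdot G_2,\qquad w(1)=0,\quad y(1)=y_0.
\end{equation}
This system has no singularity at $s=0$. For $\Psi=0$ its solution is constant. So for small
$\delta$ it has a solution on all of $[0,1]$ with $|w|+|y-y_0|=O(\delta)$, and this solution has the
stated regularity. The corresponding points $(sw,y,\varphi,T,N)$ lie in a compact subset of
$\mathcal O$.

By Lemma \ref{integrals} and the local uniqueness in the implicit function theorem, the set of $t$ at
which $S(t)$ is the state given by this solution is open and closed in the interval of existence of
$S$. Hence $S(t)$ stays in a compact set of admissible states, and so it exists for all $t\le0$.
\end{proof}

For $d\ge3$ we define $C_\psi$ by \eqref{rad}, with $N,L$ from \eqref{control} and
$\alpha,\beta,\gamma$ from \eqref{match}.

\section{The inverse boundary value problem}\label{sec5}

In this section, we apply the preceding results to the following problem.

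\medskip
{\bf Inverse Problem (IP):} Given $\Lambda_C$, determine the stiffness tensor $C$.
\medskip

We can now state the main result.

\begin{theorem}\label{main}
Let $d\ge2$ and let $C_0$ be any constant isotropic stiffness tensor. There are $\delta>0$ and an
injective map $\psi\mapsto C_\psi$ from $\mathcal X_\delta$ into the stiffness tensors of class
$C^\infty(\ov B)$, which sends $\psi=0$ to $C_0$, such that
\[
\Lambda_{C_\psi}=\Lambda_{C_0}\quad\text{on }\pa B\qquad\text{for all }\psi\in\mathcal X_\delta.
\]
Moreover, the following statements hold.
\begin{itemize}
\item[(i)] If $\psi$ vanishes near $s=1$, then $C_\psi=C_0$ near $\pa B$.
\item[(ii)] If $\psi$ is real-analytic on $[0,1]$, then $C_\psi$ is real-analytic on $\ov B$.
\item[(iii)] If $\psi''(1)\ne0$, then $C_\psi\ne C_0$ at every point of $\pa B$.
\item[(iv)] $C_{\vep\psi}\to C_0$ in $C^\infty(\ov B)$ as $\vep\to0$.
\end{itemize}
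\end{theorem}

\begin{proof}
By scaling we may assume that $C_0=C^{\xi_0}$. Let $C_\psi$ be the radial tensor defined in Section
\ref{sec4}. It is strongly convex for small $\delta$.

{\bf Step 1.} We prove that $\Lambda_{C_\psi}=\Lambda_{C_0}$.

For $d=2$, this follows from Lemmas \ref{d2} and \ref{verify}, because $L-1$ and $M-1$ are $O(r^4)$.
Let $d\ge3$. By Lemma \ref{closure} and Theorem \ref{global}, the forms
$Q_\ell=Q_{S(t)}|_{j=\ell-1}$ solve the Riccati equation on $(-\infty,0]$ for all $\ell\ge0$. The
form $Q_1$ is a multiple of $(U-V)^2$, and $T$ solves \eqref{tor}. At $r=1$ we have
$Q_\ell=Q_\ell^{\xi_0}$ and $T=1$. As $r\to0$,
\[
(\sigma,y,\varphi,T,N)=(0,y|_{s=0},1,1,1)+O(r^2),
\]
and the limit corresponds to an isotropic state $S_\xi$. So Lemma \ref{verify} applies.

{\bf Step 2.} We show that $C_\psi$ is smooth on $\ov B$, including the centre.

Let $d\ge3$. We have
\[
\theta=\tr e-e_{rr},\qquad |e_{rT}|^2=|e\hat x|^2-e_{rr}^2,\qquad
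|e_T^0|^2=|e|^2-2|e\hat x|^2+e_{rr}^2-\theta^2/m.
\]
So \eqref{rad} becomes
\begin{equation}\label{cart}
C_\psi e:e=k_0(\tr e)^2+2N|e|^2+\frac{2k_1}s(x\cdot ex)\tr e+\frac{4(L-N)}s|ex|^2
+\frac{k_2}{s^2}(x\cdot ex)^2,
\end{equation}
where $k_0=\beta^2/\alpha+\gamma-2N/m$, $k_1=\beta(1-\beta)/\alpha-\gamma+2N/m$, and $k_2$ is given by
\eqref{k2}. The functions $k_1$ and $L-N$ are analytic on $\mathcal O$ and vanish at the isotropic
points $(0,y,1,1,1)$. So each is a combination of $\sigma=sw$ and the components of $s^2\Psi$, with
analytic coefficients. By Lemma \ref{taylor}, $k_2$ is such a combination of $\sigma^2=s^2w^2$ and
the components of $s^2\Psi$. Hence all five coefficients in \eqref{cart} are smooth functions of
$s=|x|^2\in[0,1]$, and they are analytic if $\psi$ is.

For $d=2$ we write \eqref{plane} as
\[
C_\psi e:e=(K-L)(\tr e)^2+2L|e|^2+\frac{M-L}{s^2}\big(2x\cdot ex-s\tr e\big)^2.
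\]
Since $M-L$ is an analytic function of $L$ that vanishes at $L=1$, the same conclusion follows from
\eqref{L2}. This also proves (ii).

{\bf Step 3.} We verify the remaining statements.

For $d=2$ they are immediate from \eqref{L2} and $\psi(1)=\psi'(1)=0$. Let $d\ge3$. The tensor
$C_\psi$ determines $N$ and $L$, hence $T=\sqrt{NL}$. Then $\cD\varphi=(d-2)T$ and $\varphi|_{r=1}=1$
determine $\varphi$, so the map is injective. If $\psi$ vanishes near $s=1$, then $S=S_{\xi_0}$ and
$N=L=1$ there, which gives (i). At $r=1$ we have $N=1+4\psi''(1)/(d(d-2))$, which gives (iii).
Finally, if $\psi$ is replaced by $\vep\psi$, then the solution of \eqref{reg} and the coefficients in
\eqref{cart} are smooth functions of $(\vep,s)$. This gives (iv).
\end{proof}

\begin{corollary}\label{cor}
Let $\Om\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain. Let $C$ be a stiffness tensor on $\Om$
which is constant and isotropic on some ball $B'\Subset\Om$. Then there is an infinite-dimensional
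family of distinct stiffness tensors $\widetilde C$ such that
\[
\widetilde C-C\in C_c^\infty(B'),\qquad \Lambda_{\widetilde C}=\Lambda_C.
\]
The difference $\widetilde C-C$ can be made arbitrarily small in $C^\infty$. In particular,
uniqueness fails for {\rm(IP)} in the class of smooth tensors that are known near the boundary.
\end{corollary}

\begin{proof}
After a translation and a dilation, $B'=B$ and $C=C_0$ in $B$. Take any $\psi\in\mathcal X_\delta$
that vanishes near $s=1$, and replace $C$ by $C_\psi$ in $B$. In \eqref{min} we may minimize first over
the values of $v$ in $B$, keeping its trace on $\pa B$ fixed. By Theorem \ref{main}, this inner
minimum is the same for both tensors. Hence $\Lambda_{\widetilde C}=\Lambda_C$, and the rest follows
from (i) and (iv).
\end{proof}

\begin{remark}
Take $\psi=\vep(1-s)^2$ with small $\vep\ne0$. Then $C_\psi$ is real-analytic on $\ov B$, differs from
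$C_0$ at every boundary point, and has the same DtN map. So the DtN map does not even determine the
boundary values of an analytic tensor. Placed in the background $C_0$, this ball is an invisible
inclusion with a jump along its whole interface. Thus, in Theorem \ref{itp}, the condition that a
point be unmatched cannot be weakened to $C(x)\ne C_0$.
\end{remark}

\begin{remark}
Our results concern static measurements. We make no claim about measurements at a nonzero frequency
or in the time domain, or about uniqueness for generic anisotropic tensors.
\end{remark}

\end{document}
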